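\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\hY}{\hat{\mathcal Y}}\newcommand{\bA}{\overline{A}}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Kc}{K^{\mathrm{cont}}}\newcommand{\KHc}{KH^{\mathrm{cont}}}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Cone}{Cone}
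\DeclareMathOperator{\Fiber}{Fiber}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator*{\colim}{colim}

\title{Theorem of the heart for non-coherent $t$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the theorem of the heart and d\'evissage for homotopy $K$-theory $KH$ for dualizable categories with a $t$-structure of finite non-coherence rank $r$. The case $r=0$ is due to Efimov, who asked about $r>0$. On $K$-theory, a $(-n)$-coconnective functor induces an isomorphism in degrees $\geq r-n$ and a monomorphism in degree $r-n-1$, and this is sharp for all $r$ and $n$. It follows that smooth and proper dg algebras over a field are $K$-regular, and so are the integral group rings of groups of finite homological dimension.

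We also prove that the rank cannot be allowed to be infinite: the theorem of the heart for $KH$ then fails, even for compactly generated categories. The same example disproves Vogel's conjecture on the Nil groups of regular non-coherent rings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Efimov \cite{E26} proved that the map $KH(\cC^{\heartsuit})\to KH(\cC)$ is an equivalence for every small stable category $\cC$ with a bounded $t$-structure. The most general form of his theorem concerns a dualizable category $\cC$ for which the left adjoint $\hY:\cC\to\Ind(\cC)$ of the colimit functor is $t$-exact. This is a coherence hypothesis: the derived category of a ring satisfies it exactly when the ring is right coherent and regular. He asked what happens if $\hY$ only has finite amplitude \cite[Question 0.7]{E26}. In this paper we answer this question with optimal bounds, and we show that the theorem is false for infinite amplitude.

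By a \emph{weak $t$-category} we mean a dualizable category $\cC$ with an accessible $t$-structure, compatible with filtered colimits, whose heart generates $\cC$ as a localizing subcategory. Its (non-coherence) \emph{rank} is
\[
\rk(\cC)=\inf\{r\geq 0\mid \hY(\cC_{\leq 0})\subset\Ind(\cC)_{\leq r}\}\in\mathbb N\cup\{\infty\}.
\]
The dualizable $t$-categories of \cite{E26} are those of rank $0$. The rank is finite for the derived category of any ring of finite weak global dimension, and for that of any smooth and proper dg algebra over a field.

An exact functor $F:\cC\to\cD$ between dualizable categories is called \emph{generating} if its right adjoint $F^R$ is continuous and $F(\cC)$ generates $\cD$ as a localizing subcategory. We put
\[
\bA_F=\Cone(\Id_{\cC}\to F^RF).
\]
If $\cC$ is a weak $t$-category and $n\geq 1$, then $F$ is called \emph{$(-n)$-coconnective} if it is generating and $\bA_F[n]$ is left $t$-exact. For a $t$-exact generating functor this says that, on objects of the heart, $F$ is bijective on $\Ext^{<n}$ and injective on $\Ext^n$. Thus $n=1$ is the situation of d\'evissage, and $n=2$ covers the theorem of the heart. Our main result is as follows.

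\begin{theo}\label{th:main}
Let $\cC$ be a weak $t$-category of rank $\leq r<\infty$, and let $F:\cC\to\cD$ be a $(-n)$-coconnective functor, $n\geq 1$.
\begin{enumerate}
\item The map $\KHc(\cC)\to\KHc(\cD)$ is an equivalence of spectra.
\item The map $\Kc_j(\cC)\to\Kc_j(\cD)$ is an isomorphism for $j\geq r-n$ and a monomorphism for $j=r-n-1$.
\end{enumerate}
\end{theo}

For $r=0$ this is contained in \cite[Sections 4--6]{E26}, and we use that case. The range in (ii) is sharp for all $r$ and $n$ (Theorem \ref{th:sharp}).

Let $\check D(\cA)$ be the unseparated derived category of a Grothendieck abelian category $\cA$. We say that the \emph{realization map is defined} for $\cC$ if $\check D(\cC^{\heartsuit})$ is dualizable and the realization functor $\check D(\cC^{\heartsuit})\to\cC$ is strongly continuous. This is what is needed to obtain a map on localizing invariants, and it is automatic in rank $0$.

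\begin{theo}\label{th:heart}
Let $\cC$ be a weak $t$-category of rank $\leq r<\infty$ for which the realization map is defined. Then $\KHc(\check D(\cC^{\heartsuit}))\to\KHc(\cC)$ is an equivalence. The corresponding map on $\Kc_j$ is an isomorphism for $j\geq r-2$ and a monomorphism for $j=r-3$.
\end{theo}

When the rank stays bounded after adjoining Laurent variables, Theorem \ref{th:main}(ii) extends to all degrees. This has the following consequence.

\begin{theo}\label{th:regular}
The maps of non-connective spectra $K(R)\to K(R[x_1,\dots,x_a])$, $a\geq 0$, and $K(R)\to KH(R)$ are equivalences in each of the following cases.
\begin{enumerate}
\item $R$ is a smooth dg algebra over a field and $H_j(R)=0$ for $j\gg0$. For example, $R$ is smooth and proper.
\item $R=\Lambda[G]$, where $\Lambda$ is a right noetherian regular algebra over a commutative ring $k$, and every finitely generated subgroup of $G$ has finite homological dimension over $k$.
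\end{enumerate}
\end{theo}

Case (ii) is predicted by the Farrell--Jones conjecture, compare \cite[Conjecture 6.1]{BLR}.

One would like to have Theorem \ref{th:heart} whenever the realization map is defined, with no condition on the rank. For rings, the natural replacement of finite rank is Vogel's regularity \cite{Bih,Vog}. A ring is \emph{right regular in the sense of Vogel} if every right module is obtained from the finitely generated projective ones by filtered colimits and the two-out-of-three rule for short exact sequences. Neither generalization holds. The following is a part of Theorem \ref{th:counter}.

\begin{theo}\label{th:counter_intro}
There is a compactly generated weak $t$-category $\cC$ such that the realization map is defined, but $\KHc(\check D(\cC^{\heartsuit}))\to\KHc(\cC)$ is not an equivalence. Its heart is the category of modules over a ring $B$ which is right regular in the sense of Vogel and has $NK_0(B)\neq0$.
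\end{theo}

Vogel conjectured that the Nil groups of his regular rings vanish \cite[Section 4]{Bih}, so this conjecture is false. It is stated as a theorem in the preprint \cite[Theorem 2]{Vog}. That statement would imply Theorem \ref{th:regular}(ii) for $k=\Z$, but it is incompatible with our example, and we do not use it. Remark \ref{rem:check} verifies $NK_0(B)\ne0$ independently of Theorem \ref{th:main}.

The proof of Theorem \ref{th:main} has two steps. First, $\hY$ embeds $\cC$ into a category of rank $0$. Pushing out $F$ along this embedding costs $r$ degrees of coconnectivity and does not change the relative $K$-theory, which settles the case $n\geq r+2$. Second, Efimov's deformed tensor algebras trade one degree of $K$-theory for one degree of coconnectivity. We show that the rank does not grow in this process, so one can argue by descending induction on $n$.

The formulation of d\'evissage in terms of $\bA_F$ is due to Burklund and Levy \cite{BL}. Embedding into a large category of bounded objects is modelled on the work of Levy and Sosnilo on weight structures \cite{LS}, and our use of pushouts is close to that of Land and Tamme \cite{LT}. The counterexample uses the Kan--Thurston theorem \cite{KT,Lea} and Quillen's flat covers of idempotent ideals \cite{Qui}. Among the works related to \cite{E26}, He \cite{He} answers its Question 0.8 on coanalyticity, and Wei \cite{Wei} studies d\'evissage for small stable categories.

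In Section \ref{sec:rank} we establish the basic properties of the rank and state the results of \cite{E26} that we need. Theorems \ref{th:main} and \ref{th:heart} are proved in Section \ref{sec:main}, and Theorem \ref{th:regular} in Section \ref{sec:regular}. Section \ref{sec:sharp} treats sharpness, and Section \ref{sec:counter} contains the counterexample.

\medskip
\noindent{\bf Convention.} Categories are $\infty$-categories, the grading is homological, and modules are right modules unless stated otherwise. A functor is continuous if it preserves filtered colimits. An exact continuous functor is strongly continuous if its right adjoint is continuous. We write $L^{\mathrm{cont}}$ for the extension of a localizing invariant $L$ to dualizable categories \cite{E24}. Both $\Kc$ and $\KHc$ commute with filtered colimits along strongly continuous functors. In references to \cite{E26} the introduction is Section 0.

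\section{The rank of a $t$-structure}\label{sec:rank}

\subsection{Basic properties}
The $t$-structure of a weak $t$-category $\cC$ is right complete \cite[Section 2.2]{E26}. Hence $\cC_{\leq0}$ is generated by the objects of $\cC^{\heartsuit}[-m]$, $m\geq0$, under extensions and filtered colimits. In particular, left $t$-exactness of a continuous exact functor can be tested on the heart.

We give $\Ind(\cC)$ the $t$-structure $(\Ind(\cC_{\geq0}),\Ind(\cC_{\leq0}))$. The colimit functor is $t$-exact, so $\hY$ is right $t$-exact. Recall that $\hY$ is fully faithful and takes values in $\Ind(\cC^{\omega_1})$. Put
\[
\cC^{(r)}=\{x\in\cC\mid \hY(x)\in\Ind(\cC)_{\leq r}\}.
\]
This class is closed under extensions, retracts and filtered colimits, and $\cC^{(r)}[1]=\cC^{(r+1)}\supset\cC^{(r)}$. We have $\rk(\cC)\leq r$ if and only if $\cC^{\heartsuit}\subset\cC^{(r)}$. A strongly continuous functor $\Phi:\cC\to\cD$ between weak $t$-categories satisfies $\hY\Phi\cong\Ind(\Phi)\hY$. Therefore
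\begin{equation}\label{eq:funct}
\Phi(\cC_{\leq0})\subset\cD_{\leq m}\quad\Longrightarrow\quad\Phi(\cC^{(r)})\subset\cD^{(r+m)}.
\end{equation}

\begin{example}\label{ex:ring}
Let $R$ be a ring. Modules which are compact in $D(R)$ lie in $D(R)^{(0)}$, and so do their filtered colimits. Thus $\rk D(R)=0$ if $R$ is right noetherian and regular. By Lazard's theorem flat modules lie in $D(R)^{(0)}$, so $\rk D(R)$ is at most the weak global dimension of $R$.
\end{example}

\begin{example}\label{ex:laurent}
Put $\cC[\Z^s]=\Fun(B\Z^s,\cC)$, with the pointwise $t$-structure. The induction functor $\iota:\cC\to\cC[\Z]$ is generating and $t$-exact. Every $x\in\cC[\Z]$ is the cone of an endomorphism of $\iota\iota^R(x)$. By \eqref{eq:funct} and induction, $\cC[\Z^s]$ is a weak $t$-category of rank $\leq\rk(\cC)+s$. If $F:\cC\to\cD$ is $(-n)$-coconnective, then so is $F[\Z^s]$, since its right adjoint is computed pointwise.
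\end{example}

\subsection{Coconnective functors}

\begin{prop}\label{prop:target}
Let $\cC$ be a weak $t$-category and let $F:\cC\to\cD$ be $(-n)$-coconnective, $n\geq1$.
\begin{enumerate}
\item $\cD$ is a weak $t$-category with $\cD_{\leq0}=\{x\mid F^R(x)\in\cC_{\leq0}\}$, and $F$ is $t$-exact.
\item $\cD_{\leq0}$ is generated by $F(\cC_{\leq0})$ under extensions and filtered colimits.
\item $\rk(\cD)\leq\rk(\cC)$.
\item If $n\geq2$, then $F$ induces an equivalence of hearts.
\end{enumerate}
\end{prop}

\begin{proof}
Write $U=F^R$. This functor is continuous and conservative.

(i) Take the accessible $t$-structure whose connective part is generated by $F(\cC_{\geq0})$ under colimits and extensions \cite[Proposition 1.4.4.11]{HA}. By adjunction its coconnective part is as stated, so it is compatible with filtered colimits. The functor $UF$ is an extension of $\bA_F$ by $\Id$, hence left $t$-exact. So $F$ is $t$-exact, and $F(\cC^{\heartsuit})\subset\cD^{\heartsuit}$ generates $\cD$.

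(ii) Given $x\in\cD_{\leq0}$, put $x_0=x$ and $x_{m+1}=\Cone(FUx_m\to x_m)$. The map $UFUx_m\to Ux_m$ is a retraction of the unit. Hence the map $Ux_m\to Ux_{m+1}$ is zero, and
\begin{equation}\label{eq:step}
Ux_{m+1}\cong\bA_F(Ux_m)[1].
\end{equation}
The first fact gives $\colim_m x_m=0$, and the second gives $Ux_m\in\cC_{\leq0}$ for all $m$. So $x$ is the colimit of the objects $\Fiber(x\to x_m)$. Each of them is an iterated extension of the objects $F(Ux_l)$, $l<m$.

(iii) follows from (ii) and \eqref{eq:funct}.

(iv) For $y\in\cC^{\heartsuit}$ we have $\tau_{\geq0}UFy\cong y$, so $F$ is fully faithful on the heart. If $x\in\cD^{\heartsuit}$ and $n\geq2$, then $x_1\in\cD_{\leq-1}$ by \eqref{eq:step}. Hence $x\cong\pi_0FUx\cong F(\pi_0Ux)$.
\end{proof}

\begin{prop}\label{prop:ext}
A $t$-exact generating functor $F:\cC\to\cD$ between weak $t$-categories is $(-n)$-coconnective if and only if for all $x,y\in\cC^{\heartsuit}$ the map $\Ext^i(x,y)\to\Ext^i(Fx,Fy)$ is bijective for $i<n$ and injective for $i=n$.
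\end{prop}

\begin{proof}
By adjunction, the condition on $\Ext$ groups says that $\Hom(x,\bA_Fy)\in\Sp_{\leq-n}$ for all $x,y\in\cC^{\heartsuit}$. We know that $\bA_Fy\in\cC_{\leq1}$. Taking for $x$ its top homotopy object, we see that the condition is equivalent to $\bA_Fy\in\cC_{\leq-n}$.
\end{proof}

In rank $0$ our terminology therefore agrees with \cite[Definition 4.2, Remark 4.3]{E26}.

\subsection{Reminder on Efimov's results}

\begin{theo}[{\cite[Theorems 4.1 and 5.1]{E26}}]\label{th:rank0}
Let $F:\cC\to\cD$ be $(-n)$-coconnective, with $\rk(\cC)=0$. Then $\Cone\Kc(F)\in\Sp_{\leq-n-1}$. If $n\geq2$, then $\KHc(F)$ is an equivalence.
\end{theo}

Here $\cD$ has rank $0$ by Proposition \ref{prop:target}. The second assertion is the theorem of the heart for $\cC$ and $\cD$, whose hearts agree.

The next statement involves no $t$-structures. Let $\cC$ be dualizable and let $f:\Id_{\cC}\to H$ be a map of continuous exact endofunctors. Denote by $T(f)$ the free continuous exact monad on $H$ with unit $f$, called the deformed tensor algebra of $\Cone(f)$. The category of modules over any continuous exact monad on $\cC$ is dualizable \cite[Proposition C.1]{E24}.

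\begin{prop}[{\cite[Propositions 4.6, 4.8 and the proof of Theorem 4.1]{E26}}]\label{prop:def}
Put $G=\Cone(f)$, and let $F_f:\cC\to\Mod_{T(f)}(\cC)$ be the free module functor.
\begin{enumerate}
\item $T(f)$ has an exhaustive increasing filtration with $\Fil_0=\Id$, $\Fil_1=H$ and $\Fil_m/\Fil_{m-1}\cong G^{\circ m}$.
\item There is a generating functor $\Theta_f:\cC\to\cN$ with $\bA_{\Theta_f}\cong G[-1]$, such that for $L=K,KH$ we have
\[
\Cone L^{\mathrm{cont}}(F_f)\simeq\Cone L^{\mathrm{cont}}(\Theta_f)[1].
\]
\item Let $\Phi_0:\cC_0\to\cD$ be a generating functor. Inductively, let $\eta_l:\Id\to\Phi_l^R\Phi_l$ be the unit, and put $\cC_{l+1}=\Mod_{T(\eta_l)}(\cC_l)$ and $F_l=F_{\eta_l}$. The map of monads $T(\eta_l)\to\Phi_l^R\Phi_l$ which is the identity on $\Fil_1$ gives a factorization $\Phi_l\cong\Phi_{l+1}F_l$ with $\Phi_{l+1}$ generating. Then $\colim_l\cC_l\simeq\cD$.
\end{enumerate}
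\end{prop}

\section{Coconnectivity estimates and the theorem of the heart}\label{sec:main}

\subsection{Changing the source}
The following proposition is used both for the main theorem and for the counterexample.

\begin{prop}\label{prop:push}
Let $i:\cC\to\cE$ be a fully faithful strongly continuous functor between dualizable categories, with right adjoint $q$. Let $F:\cC\to\cD$ be a generating functor. Then there is a generating functor $F':\cE\to\cE'$ such that
\[
\bA_{F'}\cong i\circ\bA_F\circ q,\qquad \Cone L^{\mathrm{cont}}(F')\simeq\Cone L^{\mathrm{cont}}(F)
\]
for every localizing invariant $L$.
\end{prop}

\begin{proof}
Put $U=F^R$, and let $\cE'=\cE\times_{\cC}\cD$ be the pullback along $q$ and $U$. Its objects are pairs $(e,d)$ with an isomorphism $qe\cong Ud$. The projections $U':\cE'\to\cE$ and $q':\cE'\to\cD$ preserve limits and colimits, and $U'$ is conservative because $U$ is. So $U'$ has a left adjoint $F'$ and is monadic. It follows that $\cE'$ is dualizable and $F'$ is generating.

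The mapping spectra in $\cE'$ are
\[
\Hom((e,d),(e',d'))=\Hom(e,e')\times_{\Hom(qe,qe')}\Hom(d,d').
\]
From this formula we read off three facts.
\begin{itemize}
\item The left adjoint of $q'$ is $i'(d)=(iUd,d)$, and it is fully faithful.
\item For $c\in\cC$ we have $F'(ic)=(iUFc,Fc)=i'F(c)$, and the unit of $F'$ at $ic$ is obtained by applying $i$ to the unit of $F$ at $c$.
\item For $e\in\ker(q)$ we have $F'(e)=(e,0)$.
\end{itemize}
By the third fact $\bA_{F'}$ vanishes on $\ker(q)$, so $\bA_{F'}\cong\bA_{F'}iq$. By the second, $\bA_{F'}i\cong i\bA_F$. This proves the formula for $\bA_{F'}$.

The third fact also shows that $F'$ induces an equivalence
\[
\cE/i(\cC)\simeq\ker(q)\xrightarrow{\sim}\ker(q')\simeq\cE'/i'(\cD).
\]
Hence $L^{\mathrm{cont}}$ sends the square $F'i\cong i'F$ to a cocartesian square.
\end{proof}

\begin{lemma}\label{lem:embed}
Let $\cC$ be a weak $t$-category of rank $\leq r<\infty$. There is a weak $t$-category $\cE$ of rank $0$ and a fully faithful strongly continuous functor $i:\cC\to\cE$ such that $i(\cC_{\leq0})\subset\cE_{\leq r}$ and the right adjoint of $i$ is $t$-exact.
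\end{lemma}

\begin{proof}
Choose an uncountable regular cardinal $\kappa$ such that the $t$-structure restricts to $\cC^{\kappa}$. Let $\cT\subset\cC^{\kappa}$ be the subcategory of bounded objects, and put $\cE=\Ind(\cT)$. This is a weak $t$-category of rank $0$. We have
\[
\hY(\cC^{\heartsuit})\subset\Ind(\cC^{\kappa})_{[0,r]}=\Ind(\cC^{\kappa}_{[0,r]})\subset\cE.
\]
The heart generates $\cC$, so $\hY(\cC)\subset\cE$. Take $i=\hY$. Its right adjoint is the colimit functor.
\end{proof}

\subsection{Descending induction}

\begin{lemma}\label{lem:tower}
In Proposition \ref{prop:def}(iii), suppose that $\cC_0$ is a weak $t$-category of rank $\leq r$ and $\Phi_0$ is $(-n)$-coconnective. Then each $\cC_l$ is a weak $t$-category of rank $\leq r$, and each $\Phi_l$ is $(-n)$-coconnective.
\end{lemma}

\begin{proof}
Assume this for $l$, and put $G=\bA_{\Phi_l}$. The functor $G^{\circ m}$ sends $(\cC_l)_{\leq0}$ to $(\cC_l)_{\leq-mn}$. So $F_l$ is $(-n)$-coconnective by Proposition \ref{prop:def}(i). By Proposition \ref{prop:target}, $\cC_{l+1}$ is a weak $t$-category of rank $\leq r$. Next,
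\[
F_l^R\circ\bA_{\Phi_{l+1}}\circ F_l\cong\Cone(T(\eta_l)\to\Phi_l^R\Phi_l)\cong(T(\eta_l)/\Fil_1)[1].
\]
The right hand side is filtered with subquotients $G^{\circ m}[1]$, $m\geq2$. It therefore sends $(\cC_l)_{\leq0}$ to $(\cC_l)_{\leq1-2n}\subset(\cC_l)_{\leq-n}$. Parts (i) and (ii) of Proposition \ref{prop:target}, applied to $F_l$, now show that $\bA_{\Phi_{l+1}}[n]$ is left $t$-exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $r$. Let $P(n)$ be the following statement: for every weak $t$-category $\cC$ of rank $\leq r$ and every $(-n)$-coconnective functor $F:\cC\to\cD$ we have
\[
\Cone\KHc(F)=0,\qquad\Cone\Kc(F)\in\Sp_{\leq r-n-1}.
\]
We have to prove $P(n)$ for all $n\geq1$.

Suppose first that $n\geq r+2$. Apply Proposition \ref{prop:push} to the embedding from Lemma \ref{lem:embed}. The functor $\bA_{F'}\cong i\bA_Fq$ sends $\cE_{\leq0}$ to $\cE_{\leq r-n}$. So $F'$ is $(r-n)$-coconnective with source of rank $0$, and $P(n)$ follows from Theorem \ref{th:rank0}.

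It remains to deduce $P(n)$ from $P(n+1)$ for $n\geq1$. Form the sequence $(\cC_l)$ with $\Phi_0=F$. By Lemma \ref{lem:tower}, $\cC_l$ has rank $\leq r$ and $\bA_{\Phi_l}[n]$ is left $t$-exact. Thus the functor $\Theta_{\eta_l}$ from Proposition \ref{prop:def}(ii) is $(-n-1)$-coconnective. Applying $P(n+1)$ to it, we get
\[
\Cone\KHc(F_l)=0,\qquad\Cone\Kc(F_l)\in\Sp_{\leq r-n-2}[1]=\Sp_{\leq r-n-1}.
\]
The same then holds for the compositions $\cC_0\to\cC_l$. Passing to the colimit over $l$ gives $P(n)$.
\end{proof}

\begin{cor}\label{cor:nil}
Let $\cC$ be a weak $t$-category of rank $\leq r<\infty$, and let $f:\Id_{\cC}\to H$ be such that $\Cone(f)$ is left $t$-exact. Then $\KHc(F_f)$ is an equivalence and $\Cone\Kc(F_f)\in\Sp_{\leq r-1}$. In particular, $NK_j^{\mathrm{cont}}(\cC)=0$ for $j\geq r$.
\end{cor}

\begin{proof}
The functor $\Theta_f$ is $(-1)$-coconnective, so we can apply Theorem \ref{th:main} and Proposition \ref{prop:def}(ii). For the last assertion take the inclusion of a summand $f:\Id\to\Id\oplus\Id$, for which $T(f)=\mathbb S[x]\otimes-$.
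\end{proof}

\begin{cor}
Let $z$ be a central non-zero-divisor in a ring $R$. If $R/z$ has finite weak global dimension, then there is a cofiber sequence
\[
KH(R/z)\to KH(R)\to KH(R[z^{-1}]).
\]
\end{cor}

\begin{proof}
Let $F$ be the restriction of scalars from $D(R/z)$ to the kernel of $D(R)\to D(R[z^{-1}])$. This kernel is generated by the compact object $R/z$, so $F$ is generating, with right adjoint $\mathbf R\Hom_R(R/z,-)$. For an $R/z$-module $M$ we get $\bA_F(M)\cong M[-1]$. Now use Example \ref{ex:ring} and Theorem \ref{th:main}.
\end{proof}

\subsection{The realization functor}
We recall the following from \cite[Section 1.5]{E26} and \cite[Section C.5.8]{SAG}. For a Grothendieck abelian category $\cA$, the category $\check D(\cA)$ consists of the complexes of injectives, and it is generated by its heart $\cA$. Colimit-preserving functors from $\check D(\cA)$ to a presentable stable category correspond to continuous functors on $\cA$ which send short exact sequences to cofiber sequences. The realization functor corresponds to the inclusion of the heart, and it is $t$-exact.

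\begin{proof}[Proof of Theorem \ref{th:heart}]
Put $\cA=\cC^{\heartsuit}$ and $\cB=\check D(\cA)$, and let $F:\cB\to\cC$ be the realization functor. On $\cA$ it is bijective on $\Ext^{\leq1}$ and injective on $\Ext^2$ \cite[Remarque 3.1.17]{BBD}. So $F$ is $(-2)$-coconnective by Proposition \ref{prop:ext}. By Theorem \ref{th:main} it suffices to show that $\rk(\cB)\leq r$.

The functor $\Ind(F)$ is $t$-exact, is an equivalence on hearts, and sends $\hY_{\cB}(x)$ to $\hY_{\cC}(Fx)$. Hence $\pi_j\hY_{\cB}(x)=0$ for $x\in\cA$ and $j>r$. This is not yet enough, since a non-zero ind-object can have vanishing homotopy objects.

Choose an uncountable regular $\kappa$ such that the $t$-structure restricts to $\cB^{\kappa}$, and consider the continuous functor
\[
\sigma:\cA\to\Ind(\cB^{\kappa}),\qquad \sigma(x)=\tau_{\leq r}\hY_{\cB}(x).
\]
Its values are bounded and have the same homotopy objects as those of $\hY_{\cB}$. So $\sigma$ sends short exact sequences to cofiber sequences, and it extends to a colimit-preserving functor on $\cB$. We have $\colim\circ\,\sigma\cong\Id$, because this holds on $\cA$. By adjunction we obtain maps $\hY_{\cB}\to\sigma$ and $\sigma|_{\cB^{\kappa}}\to\cY$, where $\cY$ is the Yoneda embedding.

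Let $x\in\cA$, and write $\hY_{\cB}(x)=\colim_a\cY(x_a)$ with $x_a\in\cB^{\kappa}$. The composition
\[
\hY_{\cB}(x)\to \sigma(x)\cong\colim_a \sigma(x_a)\to\colim_a\cY(x_a)=\hY_{\cB}(x)
\]
becomes invertible after applying the colimit functor. Since $\hY_{\cB}$ is fully faithful, it is invertible. Thus $\hY_{\cB}(x)$ is a retract of $\sigma(x)\in\Ind(\cB)_{\leq r}$.
\end{proof}

\section{Homotopy invariance of $K$-theory}\label{sec:regular}

By the fundamental theorem of $K$-theory for stable categories \cite{Sau}, $K(\cT)[1]$ is a natural direct summand of $K(\cT\otimes\operatorname{Perf}(\mathbb S[\Z]))$ for small $\cT$. Localizing invariants of dualizable categories are determined by their values on small categories \cite[Theorem 4.10]{E24}. Hence
\begin{equation}\label{eq:bhs}
\Kc(\cC)[s]\text{ is a natural direct summand of }\Kc(\cC[\Z^s]).
\end{equation}
We use this in the classical way to lower the degree in our estimates.

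\begin{theo}\label{th:stable}
Let $\cC$ be a weak $t$-category such that $d=\sup_s\rk(\cC[\Z^s])$ is finite. Then $\Kc(F)$ is an equivalence for every $(-1)$-coconnective functor $F:\cC\to\cD$. The same holds for $F_f$ whenever $\Cone(f)$ is left $t$-exact. In particular, $NK^{\mathrm{cont}}(\cC)=0$.
\end{theo}

\begin{proof}
By \eqref{eq:bhs}, $\Cone\Kc(F)[s]$ is a summand of $\Cone\Kc(F[\Z^s])$. The latter lies in $\Sp_{\leq d-2}$ by Theorem \ref{th:main} and Example \ref{ex:laurent}. As $s$ is arbitrary, $\Cone\Kc(F)=0$. The remaining assertions follow as in Corollary \ref{cor:nil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:regular}]
We bound the rank of $\cC=D(R[x_1,\dots,x_a][\Z^s])$ independently of $a$ and $s$. Theorem \ref{th:stable} then gives $NK(R[x_1,\dots,x_a])=0$ for all $a$, which is what we need. Polynomial and Laurent extensions of a right noetherian regular ring are again such \cite[Chapter XII, \S2]{Bass}, so their derived categories have rank $0$.

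(i) Let $k$ be the base field and put $\Lambda=k[x_1,\dots,x_a][\Z^s]$. Choose $m\geq0$ with $H_j(R)=0$ for $j>m$. Give $\cC=D(R\otimes_k\Lambda)$ the $t$-structure generated by the free module. Its coconnective objects are the modules with no homology in positive degrees. The free module lies in $\cC_{[0,m]}$, so $\cC$ is a weak $t$-category.

The functor $\iota=-\otimes_kR:D(\Lambda)\to\cC$ is strongly continuous and sends $D(\Lambda)_{\leq0}$ to $\cC_{\leq m}$. By \eqref{eq:funct} it sends $D(\Lambda)_{\leq0}$ to $\cC^{(m)}$. By smoothness, there is $e\geq0$ such that the diagonal bimodule is a retract of a finite extension of bimodules $(R\otimes_kR)[j]$, $j\leq e$. So each $M\in\cC_{\leq0}$ is a retract of a finite extension of objects $\iota(M)[j]$, $j\leq e$. We conclude that $\rk(\cC)\leq m+e$.

(ii) As $K$-theory commutes with filtered colimits, we may assume that $k$ has a flat $k[G]$-resolution $P_{\bullet}$ of finite length $d$. Put $\Lambda'=\Lambda[x_1,\dots,x_a][\Z^s]$, so that $\cC=D(\Lambda'[G])$. For a $\Lambda'[G]$-module $M$, the complex $M\otimes_kP_{\bullet}$ with the diagonal action is a resolution of $M$. By Lazard's theorem, each of its terms is a filtered colimit of finite sums of copies of
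\[
M\otimes_kk[G]\cong M\otimes_{\Lambda'}\Lambda'[G].
\]
This module lies in $\cC^{(0)}$ by \eqref{eq:funct}. Hence $M\in\cC^{(d)}$ and $\rk(\cC)\leq d$.
\end{proof}

\section{Sharpness of the estimates}\label{sec:sharp}

\begin{theo}\label{th:sharp}
Let $k$ be a field, $r\geq0$ and $n\geq1$. There is a $(-n)$-coconnective functor $F:\cC\to\cD$ between compactly generated $k$-linear categories such that $\rk(\cC)=r$ and $\Kc_{r-n-1}(F)$ is not surjective.
\end{theo}

\begin{proof}
For $r=0$ such a functor $F_0$ is the ind-completion of an example in \cite[Theorem 7.1]{E26}. Use part (i) of that theorem for $n=1$, and part (ii) with parameter $n-1$ for $n\geq2$.

In general put $F=F_0[\Z^r]$. By Example \ref{ex:laurent} it is $(-n)$-coconnective, and its source has rank $\leq r$. By \eqref{eq:bhs}, the map $\Kc_{r-n-1}(F)$ has $\Kc_{-n-1}(F_0)$ as a direct summand, so it is not surjective. Theorem \ref{th:main} then forces the rank to be exactly $r$.
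\end{proof}

\section{A counterexample of infinite rank}\label{sec:counter}

Fix a prime $p$ and an odd integer $n\geq3$. Let $k=\F_p$ and let $Q$ be the cyclic group of order $p$.

\begin{theo}\label{th:counter}
There are a countable $k$-algebra $B$ and a map of $\mathbb E_1$-rings $B\to B'$ with the following properties.
\begin{enumerate}
\item $B$ is right regular in the sense of Vogel, and $\check D(\Mod\text{-}B)\simeq D(B)$.
\item The functor $D(B)\to D(B')$ is $(-n)$-coconnective. Thus $D(B')$ is a weak $t$-category with heart $\Mod\text{-}B$, and this functor is its realization functor.
\item The map $KH(B)\to KH(B')$ is not an equivalence.
\item $NK_j(B)\cong NK_{j+1}(k[Q])$ for all $j$. In particular, $NK_0(B)\neq0$.
\end{enumerate}
\end{theo}

The analogue of Theorem \ref{th:main} fails for the singular ring $k[Q]$, while it holds for the group ring of a torsion-free group with the homology of $Q$. We locate the failure in the kernel of the map between their derived categories, and then embed this kernel into $D(B)$.

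We use the following standard facts. Let $\mathfrak a$ be an ideal of a ring $\Lambda$ such that $\Lambda/\mathfrak a\Lt_{\Lambda}\Lambda/\mathfrak a\simeq\Lambda/\mathfrak a$. Then $\mathfrak a^2=\mathfrak a$, and $D(\Lambda/\mathfrak a)$ is the full subcategory of $D(\Lambda)$ formed by the complexes whose homology is annihilated by $\mathfrak a$. Base change gives a short exact sequence of dualizable categories
\begin{equation}\label{eq:ses}
0\to\cC_{\Lambda}\xrightarrow{i}D(\Lambda)\to D(\Lambda/\mathfrak a)\to0.
\end{equation}
The right orthogonal of $\cC_{\Lambda}$ is $D(\Lambda/\mathfrak a)$, and $i\circ i^R\cong-\Lt_{\Lambda}\mathfrak a$.

\subsection{The group}

\begin{lemma}\label{lem:group}
There is an extension of countable groups $1\to H\to G\to Q\to1$ with increasing unions $G=\bigcup_lG_l$ and $H=\bigcup_lH_l$, such that all $G_l$ and $H_l$ have finite cohomological dimension and all $H_l$ are acyclic.
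\end{lemma}

\begin{proof}
We use Leary's form of the Kan--Thurston theorem \cite[Theorem A]{Lea}. It assigns to a simplicial complex $X$ a locally CAT(0), hence aspherical, cubical complex $T_X$ with a homology isomorphism $T_X\to X$. The construction is functorial for injective simplicial maps, which induce $\pi_1$-injective embeddings. It preserves unions and finiteness.

For $l\geq1$ let $E_l$ be the join of $l+1$ copies of $Q$, and put $E=\bigcup_lE_l$. Let $Z_l\subset E_{l+1}$ be the cone $E_l*\{1\}$. The group $Q$ acts freely on $E$, and hence on $T_E$, which maps equivariantly to $E$. Take
\[
G=\pi_1(T_E/Q),\quad H=\pi_1(T_E),\quad G_l=\pi_1(T_{E_l}/Q),\quad H_l=\pi_1(T_{Z_l}).
\]
These groups have the required properties, since $Z_l$ is contractible and $E_l\subset Z_l\subset E_{l+1}$.
\end{proof}

Put $R=k[G]$, $S=k[Q]$ and $I=\ker(R\to S)$. The group $H$ is acyclic, so $S\Lt_RS\simeq S$. Let $\cC_R$ be the category from \eqref{eq:ses} for the ideal $I$.

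\begin{prop}\label{prop:fail}
There is a generating functor $F:\cC_R\to\cD$ such that $\bA_F\cong\Id[-n]$ and $\KHc(F)$ is not an equivalence.
\end{prop}

\begin{proof}
Let $Q$ act freely by rotations on the sphere $\mathbf S^n$. Consider the cochain algebra $A=C^*(\mathbf S^n;k)$ in the symmetric monoidal category $D(S)=\Fun(BQ,D(k))$. We have $\Cone(k\to A)\cong k[-n]$, and $A$ is a perfect complex of $S$-modules. For a group $\Gamma$ mapping to $Q$, let
\[
F_{\Gamma}:D(k[\Gamma])\to\Mod_A(D(k[\Gamma]))
\]
be the free module functor. It is generating, and $\bA_{F_{\Gamma}}\cong\Id[-n]$.

The map $\KHc(F_Q)$ is not an equivalence. Indeed, the $A$-module $A=F_Q(k)$ is compact, being a retract of $F_Q(A)=A\otimes A$. The module $S$ is an iterated extension of $p$ copies of $k$, so $[F_Q(S)]=p[A]$. On the other hand, $KH_0(S)\cong KH_0(k)=\Z$ by nil-invariance, and the generator $[S]$ is not divisible by $p$.

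The map $\KHc(F_G)$ is an equivalence. Indeed, each $k[G_l]$ has finite global dimension, so $\KHc(F_{G_l})$ is an equivalence by Theorem \ref{th:main}. The source and target of $F_G$ are the limits of those of the $F_{G_l}$ along restriction functors. Equivalently, $F_G$ is the colimit of the $F_{G_l}$ along induction functors.

By the projection formula for $BG\to BQ$, the functors in \eqref{eq:ses} for $R$ are $D(S)$-linear, and so are their right adjoints. Passing to $A$-modules gives a short exact sequence of dualizable categories
\[
0\to\Mod_A(\cC_R)\to\Mod_A(D(R))\to\Mod_A(D(S))\to0.
\]
Let $F:\cC_R\to\Mod_A(\cC_R)$ be the free module functor. Then $\bA_F\cong\Id[-n]$. Comparing the two short exact sequences, we get
\[
\Cone\KHc(F)\simeq\Cone\KHc(F_Q)[-1]\neq0.\qedhere
\]
\end{proof}

\subsection{The ring}
The next construction is Quillen's \cite{Qui}; we include the proofs. Choose a countable free left $R$-module $P$ with a surjection $\pi:P\to I$. Since $I=I^2=\pi(IP)$, there is an endomorphism $\varphi$ of $P$ with $\varphi(P)\subset IP$ and $\pi\varphi=\pi$. Put
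\[
J=\colim(P\xrightarrow{\varphi}P\xrightarrow{\varphi}\cdots).
\]
This is a flat left $R$-module with $IJ=J$ and with a surjection $\pi:J\to I$. The formula $a\cdot b=\pi(a)b$ makes $J$ a non-unital $k$-algebra. Let $B=k\oplus J$ be its unitalization. Then $\pi$ extends to a ring map $\pi:B\to R$, and $J$ is an $(R,B)$-bimodule. Note that $J^2=J$ and $\ker(\pi)\cdot J=0$.

\begin{lemma}\label{lem:morita}
The left $B$-module $J$ is flat, and $k\Lt_Bk\simeq k$. If $\cC_B$ is the category from \eqref{eq:ses} for the ideal $J$, then $\pi_!=-\Lt_BR$ restricts to an equivalence $\cC_B\simeq\cC_R$.
\end{lemma}

\begin{proof}
Lift the non-zero entries of the matrix of $\varphi$ from $I$ to $J$. This gives an endomorphism $\tilde\varphi$ of a free left $B$-module $\tilde P$, and a map $\tilde P\to P$ intertwining $\tilde\varphi$ with $\varphi$. The image of this map contains $\varphi(P)$. Its kernel is killed by $\tilde\varphi$, since $\ker(\pi)\cdot J=0$. So $J$ is the sequential colimit of $\tilde P$ along $\tilde\varphi$, and it is flat. It follows that $k\Lt_BJ=J/J^2=0$, whence $k\Lt_Bk\simeq k$.

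The map $B\to S$ factors through $k$, so $\pi_!(\cC_B)\subset\cC_R$. Let $\pi^*$ be the restriction of scalars. The kernel and cokernel of $B\to R$ are annihilated by $J$ on the right. Hence for every $L\in D(B)$ the cone of $L\to\pi^*\pi_!L$ lies in $D(k)$, the right orthogonal of $\cC_B$. This shows that $\pi_!$ is fully faithful on $\cC_B$.

Suppose that $M\in\cC_R$ is right orthogonal to $\pi_!(\cC_B)$. Then $\pi^*M\in D(k)$, so the homology of $M$ is annihilated by $\pi(J)=I$. Thus $M\in\cC_R\cap D(S)=0$, which proves essential surjectivity.
\end{proof}

Call a class of modules \emph{closed} if it is stable under direct sums and satisfies two-out-of-three for short exact sequences. A closed class is stable under sequential colimits, by the telescope sequence, and hence under retracts.

\begin{lemma}\label{lem:vogel}
A closed class $\cW$ of $B$-modules which contains $B$ contains all $B$-modules.
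\end{lemma}

\begin{proof}
Since $B$ is countable, a countable flat $B$-module is a sequential colimit of finitely generated free modules. So $\cW$ contains all countable modules of finite flat dimension. Consider the exact, colimit-preserving functor
\[
\alpha=-\otimes_RJ:\Mod\text{-}R\to\Mod\text{-}B.
\]

We first show that $J\in\cW$. Let $M_l$ be the kernel of $R\to k\otimes_{k[H_l]}R$. It is a right ideal of finite flat dimension, and $I=\bigcup_lM_l$. Moreover $M_l\Lt_RS=0$, because $H_l$ is acyclic and acts trivially on $S$.

For $a\in J$, the action of $\pi(a)$ on the right $B$-module $J$ factors as $J\subset B\xrightarrow{a\cdot}J$. So for any left $B$-module $L$, the left $R$-modules $\Tor^B_j(J,L)$, $j>0$, are annihilated by $I$. They are therefore killed by $M_l\Lt_R-$, and we obtain
\[
\alpha(M_l)\Lt_BL\simeq M_l\Lt_R(J\Lt_BL)\simeq M_l\Lt_R(J\otimes_BL).
\]
Thus the countable module $\alpha(M_l)$ has finite flat dimension, and it belongs to $\cW$. By flatness of $J$ over $R$ we have $J=IJ\cong\alpha(I)=\colim_l\alpha(M_l)$. Hence $J\in\cW$.

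Next, the $R$-modules $M$ with $\alpha(M)\in\cW$ form a closed class. It contains $R$, and so it contains all modules of finite projective dimension. Every $R$-module $M$ is the sequential colimit of such modules, namely of the $M\otimes_{k[G_l]}R$. So $\alpha(M)\in\cW$ for all $M$.

Finally, $k=B/J\in\cW$, so $\cW$ contains all modules annihilated by $J$. For any $B$-module $L$, the kernel and cokernel of the multiplication map
\[
\alpha(L\otimes_BR)=L\otimes_BJ\to L
\]
are annihilated by $J$. We conclude that $L\in\cW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
(i) A class which is stable under filtered colimits and satisfies two-out-of-three is closed. So $B$ is regular by Lemma \ref{lem:vogel}. Let $X$ be an acyclic complex of injective $B$-modules. The modules $L$ for which $\Hom_B(L,X)$ is acyclic form a closed class containing $B$, so all modules have this property. Taking for $L$ the cycle modules of $X$, we see that $X$ is contractible. Hence the localization $\check D(\Mod\text{-}B)\to D(B)$ is an equivalence.

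(ii), (iii) By Lemma \ref{lem:morita} we can regard the functor $F$ from Proposition \ref{prop:fail} as defined on $\cC_B$. Apply Proposition \ref{prop:push} to the embedding $\cC_B\to D(B)$. We get a generating functor $F':D(B)\to\cE'$ such that $\KHc(F')$ is not an equivalence and
\[
\bA_{F'}\cong(-\Lt_BJ)[-n].
\]
Since $J$ is left flat, $F'$ is $(-n)$-coconnective. The object $F'(B)$ is a compact generator of $\cE'$, and we take $B'$ to be its endomorphism ring. By Proposition \ref{prop:target}, $F'$ is $t$-exact and induces an equivalence of hearts. By (i) and the universal property of $\check D$, it is the realization functor.

(iv) We have $NK(k)=0$, and $NK(R)=0$ by Theorem \ref{th:regular}. The sequences \eqref{eq:ses} for $B$ and $R$ give
\[
NK(B)\simeq NK^{\mathrm{cont}}(\cC_B)\simeq NK^{\mathrm{cont}}(\cC_R)\simeq NK(S)[-1].
\]
Let $g$ be a generator of $Q$. The unit $1+(g-1)x$ of the commutative ring $S[x]$ is not constant, so it defines a non-zero class in $NK_1(S)$.
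\end{proof}

\begin{remark}\label{rem:check}
One can see that $NK_0(B)\neq0$ without Theorem \ref{th:main}. The $G_l$ are torsion-free CAT(0) groups, so $NK_1(R)=0$ by the Farrell--Jones conjecture for such groups \cite{Weg}. Milnor's Mayer--Vietoris sequence then embeds $NK_1(S)$ into $NK_0(R\times_Sk)$. The map $B\to R\times_Sk$ is surjective with square-zero kernel, so it induces an isomorphism on $NK_0$.

Vogel's conjecture also fails for the connective Nil groups, which is the form stated in \cite{Bih}. The ring $B[\Z]$ is regular in his sense \cite[Proposition 4]{Bih}, and its reduced group $\operatorname{Nil}_0$ is $NK_1(B[\Z])$, which contains $NK_0(B)$ as a summand.
\end{remark}

\end{document}
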